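\documentclass[a4paper,11pt]{article}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=.8cm,label=\roman*)}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{remark*}{Remark}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\THR}{THR}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\hgt}{ht}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
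\newcommand{\p}{\mathfrak{p}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\dy}{\mathrm{dy}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\begin{center}\LARGE{The Gersten conjecture for Witt groups at the prime two}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{.05cm}

\begin{abstract}
This paper uses the geometric fixed points of real topological Hochschild homology to study Witt groups of symmetric bilinear forms over regular local rings in which $2$ is not a unit. We show that the Gersten conjecture is false in this generality. The Witt group need not inject into that of the fraction field, purity can fail, and the Gersten complex can have cohomology in any prescribed degree. In dimension at most four we calculate the kernel and the defect of purity in terms of the divisor $2=0$. For quadratic forms we prove that injectivity does hold in dimension at most three.
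\end{abstract}

\tableofcontents

\section*{Introduction}
\phantomsection\addcontentsline{toc}{section}{Introduction}

The Witt group $W(R)$ of a commutative ring classifies non-degenerate symmetric bilinear forms up to metabolic ones. Suppose that $R$ is a regular local ring of dimension $d$, with fraction field $K$ and residue field $k$. The question whether $W(R)\to W(K)$ is injective goes back to Knebusch's work on bilinear forms over schemes \cite{Kne}, which makes no assumption on $2$. It is the first part of the Gersten conjecture for Witt groups, due to Pardon \cite{Par82}, which asks for the exactness of a complex
\begin{equation}\label{gersten}
0\to W(R)\to W(K)\to\bigoplus_{\hgt\p=1}W(\kappa(\p))\to\bigoplus_{\hgt\p=2}W(\kappa(\p))\to\dots\to W(k)\to0.
\end{equation}
We place $W(R)$ in degree $-1$. Exactness in degree $0$ is called purity. It says that $W(R)$ maps onto the group $W_\nr(R)\subset W(K)$ of classes which extend over every prime of height one.

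When $2$ is a unit a great deal is known. Injectivity holds for $d\leq3$ by Ojanguren \cite{Oja} and Pardon \cite{Par84}. The whole complex is exact if $d\leq4$ \cite{BW}, if $R$ contains a field \cite{OP}, \cite{BGPW}, or if $R$ is unramified \cite{Jac}. The conjecture is usually stated with $2$ invertible, since the methods of these papers require it. The framework of Poincar\'e categories has since removed this assumption from the localization, d\'evissage and homotopy invariance theorems for symmetric forms \cite{II}, \cite{III}, \cite{CHN}, \cite{Sch}. Our aim is to decide whether it can be removed from the Gersten conjecture. It cannot, and we determine what replaces the conjecture in low dimensions.
\\

The starting point is the formula of Dotto, Moi, Patchkoria and Reeh \cite{DMPR} for the geometric fixed points of real topological Hochschild homology,
\[
\Phi^{\Z/2}\THR(R)\simeq\Phi^{\Z/2}HR\wedge^{\mathbf L}_{HR}\Phi^{\Z/2}HR .
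\]
Here $R$ acts through the multiplicative norm. On $\pi_0$ this is the action of $R$ on $M=R/2$ by squares, and the formula gives the ring $T(R)=M\otimes_RM$. This ring receives a trace map from $W(R)$. The point is that $R/2$ can be singular although $R$ is regular. The Frobenius of $R/2$ is then not flat, and $T(R)$ can have torsion which remembers a generically hyperbolic form. The next theorem is proved in this way in \S\ref{secexample}.

\begin{theorem*}
Let $R$ be a regular local ring in which $2=xy+z^2$, where $x,y,z$ are part of a regular system of parameters. Then the form
\[
\begin{pmatrix}xz&1\\1&yz\end{pmatrix}
\]
is hyperbolic over $K$, and its class in $W(R)$ is not zero.
\end{theorem*}

This applies to the localization of $\Z[x,y,z]/(xy+z^2-2)$ at $(x,y,z)$, to its completion, and to its strict henselization.

The rest of the complex \eqref{gersten} is controlled by a second property of the module $M$: over a regular ring it has flat dimension at most one. In \S\ref{seccomp} we deduce that $W(R)$ is the symmetric $L$-group $L^s_0(R)$ and that $L^s_{-1}(R)=L^s_{-2}(R)=0$, for every regular local ring in which $2\neq0$. Comparisons of this kind were proved in \cite{III} in a range of degrees depending on $d$, and by Schlichting \cite{Sch} for regular rings which contain a field or are smooth over a Dedekind domain.

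We then run the spectral sequence of Balmer and Walter \cite{BW}. It acquires additional rows, because skew-symmetric forms over a field of characteristic $2$ need not be metabolic. These rows are copies of a complex
\[
C^p_\dy(R)=\bigoplus_{\hgt\p=p,\ 2\in\p}W(\kappa(\p)),
\]
which we call the dyadic complex. Let $H^p_\dy(R)$ be its cohomology, and for $p\geq1$ let $H^p(R)$ be the cohomology of \eqref{gersten}. In \S\ref{seclow} we obtain the following.

\begin{theorem*}
Let $R$ be a regular local ring of mixed characteristic $(0,2)$ and dimension at most $4$. There is an exact sequence
\[
0\longrightarrow H^2_\dy(R)\longrightarrow W(R)\longrightarrow W_\nr(R)\longrightarrow H^3_\dy(R)\longrightarrow0 .
\]
Moreover $H^1(R)\cong H^4_\dy(R)$ and $H^2(R)=0$.
\end{theorem*}

The top group $H^d_\dy(R)$ is governed by a parity condition. We say that $R/2$ has \emph{even index} if the length of $A/gA$ is even for every one-dimensional quotient domain $A$ of $R/2$ and every non-zero $g\in A$. Our main result, proved in \S\ref{secall}, is the following.

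\begin{theorem*}
Let $R$ be an excellent regular local ring of mixed characteristic $(0,2)$ and dimension $d\geq2$. If $R/2$ has even index, the complex \eqref{gersten} is not exact in degree $d-3$. For $d=2,3$ the complex is exact if and only if $R/2$ does not have even index.

For every $p\geq-1$ there is a regular local ring of dimension $p+3$ for which \eqref{gersten} is not exact in degree $p$. It can be chosen to be essentially of finite type over $\Z$, or to be complete with separably closed residue field.
\end{theorem*}

For instance, injectivity fails for the two-dimensional ring $\Z_2[[x,y]]/(x^2+xy+y^2-2)$, and purity fails in dimension three. By the preceding theorem, the dimension $p+3$ is the smallest possible in mixed characteristic $(0,2)$ when $p\leq2$.

These examples do not contradict the Grothendieck--Serre conjecture (see \cite{Ces} for a survey), since the isometry groups of our bilinear forms are not reductive over $R$. The case of orthogonal groups concerns the Witt group $W^q$ of non-singular quadratic forms. For these the ring $T(R)$ gives a positive answer, as we show in \S\ref{secquad}. This extends the theorem of Ojanguren and Pardon to rings in which $2$ is not a unit.

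\begin{theorem*}
Let $R$ be a regular domain of dimension at most $3$ in which $2\neq0$. Then $W^q(R)\to W^q(K)$ is injective. If $R$ is local, two non-singular quadratic forms over $R$ which are isometric over $K$ are isometric over $R$.
\end{theorem*}

\begin{remark*}
We prove nothing about the Gersten conjecture for rings in which $2$ is a unit.

For a field $F$ of characteristic $2$, the maps $W(F)\to T(F)$ and $T(F)\to W^q(F)$ that we use are due to Kato \cite{Kato}. They were related to real topological cyclic homology in \cite{DMP} and \cite{Dotto}. The square of the Wu class, by which we define the trace, also appears in the work of Weiss \cite{Weiss}.

The first theorem implies that $K^M_3(R)/2\to K^M_3(K)/2$ need not be injective (Corollary \ref{milnor}), in contrast with the equicharacteristic case \cite{Kerz}. We recall a recent announcement, which we attribute to Feld but have not been able to consult, of a ramified counterexample for Quillen $K$-theory with finite coefficients. We claim no priority for this $K$-theoretic phenomenon.
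\end{remark*}

\subsection*{Notation and conventions}

Rings are commutative and carry the trivial involution, and regular rings are Noetherian. The maximal ideal of a local ring is $\m$, and $\ell$ denotes length. We write $\la u\ra$ for the form of rank one with value $u$, and $[a,b]$ for the form with matrix $\left(\begin{smallmatrix}a&1\\1&b\end{smallmatrix}\right)$.

Complexes are graded homologically, and $\pi_i$ denotes homology. An object is $m$-connective if $\pi_i=0$ for $i<m$, and $m$-truncated if $\pi_i=0$ for $i>m$. We write $\cD(A)$ for the stable $\infty$-category of perfect complexes over $A$, $\hom$ for mapping spectra, and $D=\hom_A(-,A)$. Tensor products of complexes are derived.

\section{Background}

\subsection{The Frobenius module}\label{secfrob}

Let $A$ be a ring. The $\Z/2$-spectrum $HA$ is a module over the norm $N_e^{\Z/2}HA$, so its geometric fixed points are a module over $HA$. As in \cite[\S5.4]{DMPR} we call this the Frobenius module structure. The Tate construction $\Lambda_A:=(HA)^{t\Z/2}$ is an $HA$-module in the same way, and $\Phi^{\Z/2}HA=\tau_{\geq0}\Lambda_A$. The homotopy groups of $\Lambda_A$ are the Tate cohomology groups of $\Z/2$ with coefficients in $A$, and $a\in A$ acts on them by multiplication by $a^2$.

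\begin{defn}
The Frobenius module $M_A$ is the group $A/2$ with the action $a\cdot m=a^2m$. We let $T(A):=M_A\otimes_AM_A$, which is a commutative ring.
\end{defn}

By the geometric fixed points formula of \cite[\S2.5]{DMPR} there is an isomorphism $\pi_0\Phi^{\Z/2}\THR(A)\cong T(A)$, see also \cite{Hog}. If $2$ is a non-zero-divisor in $A$, then
\begin{equation}\label{tate}
\pi_{2i}\Lambda_A\cong M_A\qquad\text{and}\qquad\pi_{2i+1}\Lambda_A=0 .
\end{equation}
Both $M_A$ and $\Lambda_A$ commute with localization, since inverting $a^2$ is the same as inverting $a$.

\subsection{\texorpdfstring{$L$}{L}-theory and surgery}\label{secsurgery}

A Poincar\'e category $(\cC,\cQ)$ is a stable $\infty$-category with a quadratic functor $\cQ$ from $\cC^{op}$ to spectra, whose bilinear part is given by a perfect duality $D_\cQ$. A Poincar\'e object is a pair of $X\in\cC$ and $q\in\Omega^\infty\cQ(X)$ for which the associated map $X\to D_\cQ X$ is an equivalence. The shift $\Sigma^n\cQ$ has duality $\Sigma^nD_\cQ$. We will use the following results, which build on Ranicki's algebraic surgery \cite{Ran}.

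\begin{enumerate}[label=(L\arabic*),leftmargin=1.1cm]
\item The group $L_{-n}(\cC,\cQ)$ consists of the cobordism classes of Poincar\'e objects for $\Sigma^n\cQ$. A class is zero precisely when the object has a Lagrangian \cite[\S2.3]{I}.

\item Let $(X,q)$ be a Poincar\'e object. A map $U\to X$ and a null-homotopy of $q|_U$ determine a Poincar\'e object $X_U$ which is cobordant to $X$, with underlying object $\fib(X/U\to D_\cQ U)$. It is called the result of surgery on $U$ \cite[\S2.4]{II}.

\item Let $\cC'\subset\cC$ be a thick subcategory which is closed under the duality, and give $\cC/\cC'$ the left Kan extension of $\cQ$. There is a long exact sequence of $L$-groups. If a form on $Y\in\cC$ becomes Poincar\'e in $\cC/\cC'$, its boundary is represented by a form on the cofiber of $Y\to D_\cQ Y$ \cite[\S4.4]{II}.

\item The category $\cD(A)$ has Poincar\'e structures $\cQ^q\to\cQ^{gs}\to\cQ^s$ with duality $D$. The outer two are the homotopy orbits and the homotopy fixed points of $\hom_A(X\otimes X,A)$. There are fiber sequences
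\begin{gather*}
\cQ^q(X)\to\cQ^s(X)\to\hom_A(X,\Lambda_A),\qquad
\cQ^q(X)\to\cQ^{gs}(X)\to\hom_A(X,\Phi^{\Z/2}HA),\\
\cQ^{gs}(X)\to\cQ^s(X)\to\hom_A(X,\tau_{<0}\Lambda_A),
\end{gather*}
and the double suspension makes the $L$-groups of $\cQ^q$ and $\cQ^s$ four-periodic \cite[\S3.5, \S4.2]{I}.

\item Write $L^q_n(A)$, $L^{gs}_n(A)$ and $L^s_n(A)$ for the resulting $L$-groups. Placing a form in degree zero gives an isomorphism $W(A)\cong L_0^{gs}(A)$. The groups $L^q_0(A)$ and $L^q_2(A)$ are the Witt groups of non-singular quadratic and skew-quadratic forms \cite[\S1.2]{III}, \cite{Ran}.
\end{enumerate}

We record two standard surgery arguments, one from above and one from below (compare \cite[\S1]{III}).

\begin{lemma}\label{above}
Let $(\cC,\cQ)$ be a Poincar\'e category with a $t$-structure. Suppose that $\cQ(U)$ is $(-1)$-truncated and $D_\cQ U$ is $0$-truncated for every $1$-connective $U$.
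\begin{enumerate}
\item Every Poincar\'e object is cobordant to a $0$-truncated one.
\item If a $0$-truncated Poincar\'e object has a Lagrangian, it has a $0$-truncated Lagrangian.
\end{enumerate}
\end{lemma}

\begin{proof}
For i), the form vanishes on $U=\tau_{\geq1}X$, and $X_U=\fib(\tau_{\leq0}X\to D_\cQ U)$ is $0$-truncated.

For ii), a Lagrangian $L\to X$ is a Poincar\'e object in the category of arrows of $\cC$, for the quadratic functor $\fib(\cQ(X)\to\cQ(L))$, see \cite[\S2.3]{I}. Let $U=\tau_{\geq1}L$. The map $U\to X$ is null, so the arrow $(U\to0)$ maps to $(L\to X)$. The form restricts to an element of $\pi_0\Omega\cQ(U)=0$, and the dual of $(U\to0)$ is $(\Omega D_\cQ U\to0)$. Surgery leaves $X$ unchanged and replaces $L$ by $\fib(\tau_{\leq0}L\to\Omega D_\cQ U)$, which is $0$-truncated.
\end{proof}

\begin{lemma}\label{below}
Let $A$ be a local ring with residue field $k$, and let $(X,q)$ be a Poincar\'e object of $\cD(A)$ for a Poincar\'e structure with duality $\Sigma^nD$. Represent $X$ by a minimal complex of free modules, and let $U\subset X$ be the subcomplex of terms of degree at most $m$, where $2m<n$. If $q|_U$ is null, the homology of $X_U\otimes k$ lies in the degrees $m<i<n-m$.
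\end{lemma}

\begin{proof}
The differential of $X\otimes k$ is zero. Thus $(X/U)\otimes k$ is the part of $X\otimes k$ in degrees $i>m$. Similarly, the map $X\simeq\Sigma^nDX\to\Sigma^nDU$ identifies $\Sigma^nDU\otimes k$ with the part of $X\otimes k$ in degrees $i\geq n-m$. As $n-m>m$, the map $(X/U)\otimes k\to\Sigma^nDU\otimes k$ is surjective on homology, and bijective in degrees $i\geq n-m$.
\end{proof}

\section{The trace of a bilinear form}

\subsection{The construction of the trace}

Let $A$ be a local ring and $\beta$ a non-degenerate symmetric bilinear form on a finitely generated free module $P$. The Wu class
\[
v\colon P\longrightarrow M_A,\qquad v(e)=\beta(e,e)\bmod 2,
\]
is additive, and it is $A$-linear for the Frobenius module structure. The inverse of $\beta$ is an element $\beta^{-1}\in P\otimes_AP$.

\begin{defn}
The trace of $(P,\beta)$ is the element $\tr(P,\beta):=(v\otimes v)(\beta^{-1})$ of $T(A)$.
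\end{defn}

This is modeled on the trace map from real $K$-theory to $\THR$, but we will only use the explicit formula.

\begin{prop}\label{trace}
The trace defines a ring homomorphism $\tr\colon W(A)\to T(A)$, and $\tr\la u\ra=u^{-1}\otimes u$.
\end{prop}

\begin{proof}
By construction the trace only depends on the isometry class. If $\beta$ has matrix $(g_{ij})$ with inverse $(g^{ij})$, then
\begin{equation}\label{formula}
\tr(P,\beta)=\sum_{i,j}(g^{ij})^2g_{ii}\otimes g_{jj}.
\end{equation}
This expression is additive under orthogonal sums and multiplicative under tensor products, and it has the stated value on $\la u\ra$. In a suitable basis a metabolic form has matrix $\left(\begin{smallmatrix}0&1\\1&S\end{smallmatrix}\right)$, with inverse $\left(\begin{smallmatrix}-S&1\\1&0\end{smallmatrix}\right)$. If $i$ or $j$ lies in the first block then $g_{ii}\otimes g_{jj}=0$, and if both lie in the second block then $g^{ij}=0$. So the trace of a metabolic form is zero.
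\end{proof}

\subsection{A generically hyperbolic form}\label{secexample}

\begin{theorem}\label{example}
Let $R$ be a regular local ring in which $2=xy+z^2$, where $x,y,z$ are part of a regular system of parameters. Then $[xz,yz]$ is hyperbolic over $K$, and its class in $W(R)$ is not zero.
\end{theorem}

\begin{proof}
We have
\begin{equation}\label{square}
1-xyz^2=1-(2-z^2)z^2=(1-z^2)^2 .
\end{equation}
Thus the form is non-degenerate, and its determinant is minus a square. The element $xy+z^2$ is not zero, so $K$ does not have characteristic $2$, and the form is hyperbolic over $K$.

Let $\bar R$ be the quotient of $R$ by $x^2,y^2,z^2,xy$ and by the remaining parameters. It is an Artinian local ring of length $6$ in which $2=0$. A choice of coefficient field therefore identifies it with
\[
\bar R\cong k[x,y,z]/(x^2,y^2,z^2,xy),
\]
which has basis $1,x,y,z,xz,yz$. Every square in $\bar R$ lies in $k$, so there is a ring homomorphism $T(R)\to\bar R\otimes_k\bar R$.

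For $a,b\in\m$, formula \eqref{formula} gives
\[
\tr[a,b]=(1-ab)^{-2}\,\big(b^2a\otimes a+a\otimes b+b\otimes a+a^2b\otimes b\big).
\]
Since $a^2$ and $b^2$ vanish in $\bar R$, the image of $\tr[xz,yz]$ in $\bar R\otimes_k\bar R$ is
\[
xz\otimes yz+yz\otimes xz .
\]
This is a sum of two distinct basis elements, and Proposition \ref{trace} finishes the proof.
\end{proof}

\subsection{Milnor \texorpdfstring{$K$}{K}-theory}

The trace also locates this class in the filtration of $W(R)$ by the powers of the ideal $I$ of forms of even rank. The result is not used in the later sections.

\begin{cor}\label{milnor}
Let $R$ be as in Theorem \ref{example}, with infinite residue field. Then the class $w$ of $[xz,yz]$ lies in $I^3$ and not in $I^4$, and the map $K_3^M(R)/2\to K_3^M(K)/2$ is not injective.
\end{cor}

\begin{proof}
Let $a,b\in\m$, and let $e_1,e_2,e_0$ be the standard basis of $[a,b]\perp\la-1\ra$. The vectors $e_1+e_0$ and $e_2+e_0$ are orthogonal, with values $a-1$ and $b-1$. Comparing determinants gives
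\begin{equation}\label{diagonal}
[a,b]=\la1\ra-\la1-a\ra-\la1-b\ra+\la(1-a)(1-b)(1-ab)\ra
\end{equation}
in $W(R)$. Every form over $R$ is an orthogonal sum of forms $\la u\ra$ and of forms $[a,b]$ with $a,b\in\m$. Hence $I$ is additively generated by the classes $1-\la u\ra$. As for fields, the rule $\{u_1,\dots,u_n\}\mapsto\prod_i(1-\la u_i\ra)$ then defines a surjection $K_n^M(R)/2\to I^n/I^{n+1}$.

The trace sends $I$ into the kernel $J$ of the multiplication $\bar R\otimes_k\bar R\to\bar R$. This ideal is generated by three elements of square zero, so $J^4=0$ and $w\notin I^4$.

Now put $a=xz$ and $b=yz$. By \eqref{square} and \eqref{diagonal} we have $w=(1-\la1-a\ra)(1-\la1-b\ra)$. To see that $w\in I^3$ it suffices to show that $\{1-a,1-b\}$ is divisible by $2$ in $K^M_2(R)$, which equals $K_2(R)$ by \cite{vdK}. We use the Dennis--Stein symbols $\la r|s\ra$ of \cite[III.5.11]{Weibel}. They are antisymmetric, they equal $\{r,1-rs\}$ if $r$ is a unit, and they satisfy
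\[
\la r|t\ra+\la s|t\ra=\la r+s-rst|t\ra,\qquad\la r|st\ra=\la rs|t\ra+\la rt|s\ra .
\]
With $c=(a-1)/(1-b)$ we find $\la a|b\ra=\la c|b\ra+\la1|b\ra=\{c,(1-ab)/(1-b)\}$. Modulo $2$ this is $\{1-a,1-b\}$, because $1-ab$ is a square and $\{-u,u\}=0$. On the other hand
\[
\la xz|yz\ra=\la xyz|z\ra+\la xz^2|y\ra=\la2z-z^3|z\ra+\la2x-x^2y|y\ra=2\la z|z\ra+2\la x|y\ra .
\]

Thus $w$ is a non-zero element of $I^3/I^4$. Any preimage in $K_3^M(R)/2$ is non-zero, and it maps to zero in $I^3(K)/I^4(K)$. The latter group is $K_3^M(K)/2$ by \cite{OVV}.
\end{proof}

\section{The symmetric \texorpdfstring{$L$}{L}-theory of a regular local ring}

In this section $R$ is a regular local ring of dimension $d$ in which $2\neq0$.

\subsection{The comparison of the Witt group and symmetric \texorpdfstring{$L$}{L}-theory}\label{seccomp}

\begin{theorem}\label{comparison}
The map $W(R)\to L_0^s(R)$ is an isomorphism, and $L^s_{-1}(R)=L^s_{-2}(R)=0$.
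\end{theorem}

The difference between $\cQ^{gs}$ and $\cQ^s$ is measured by $\Lambda':=\tau_{<0}\Lambda_R$. The proof rests on the following estimate, which does not depend on $d$.

\begin{lemma}\label{flat}
The Frobenius module $M_R$ has flat dimension at most one. If $X\in\cD(R)$ is $m$-truncated, then $X\otimes\Lambda'$ is $(m-1)$-truncated.
\end{lemma}

\begin{proof}
Let $x_1,\dots,x_d$ be a regular system of parameters. We can compute $\Tor^R_i(k,M_R)$ with the Koszul complex, and $x_j$ acts on $M_R$ as $x_j^2$. Since $x_1^2,\dots,x_d^2$ is again a regular sequence,
\[
\Tor_i^R(k,M_R)\cong H_i(x_1^2,\dots,x_d^2;R/2)\cong\Tor_i^R\big(R/(x_1^2,\dots,x_d^2),R/2\big),
\]
where $R/2$ has its ordinary module structure. This vanishes for $i\geq2$. The same argument applies to each localization $R_\p$. Over a Noetherian ring the flat dimension of a module is detected by the residue fields $\kappa(\p)$ \cite[Proposition 5.3.F]{AF}, which proves the first claim.

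By \eqref{tate}, the module $\Lambda'$ is a filtered colimit of iterated extensions of the modules $\Sigma^{-2i}M_R$ with $i\geq1$. Each $X\otimes\Sigma^{-2i}M_R$ is $(m+1-2i)$-truncated, and the second claim follows.
\end{proof}

\begin{proof}[Proof of \ref{comparison}]
Let $n\in\{0,1,2\}$ and let $(X,q)$ be a Poincar\'e object for $\Sigma^n\cQ^s$. Since $R$ is regular, $\cD(R)$ carries the standard $t$-structure. If $U$ is $m$-connective, then $DU$ is $(-m)$-truncated and $\cQ^s(U)$ is $(-2m)$-truncated, and $\pi_{-2m}\cQ^s(U)$ is the group of $(-1)^m$-symmetric forms on $\pi_mU$.

We first arrange that $X$ is $0$-truncated. For $n\leq1$ this is Lemma \ref{above}. For $n=2$, surgery on $\tau_{\geq2}X$ makes $X$ $1$-truncated. Then $X\otimes K$ is concentrated in degree $1$ by duality, and it carries a non-degenerate skew-symmetric form. Let $N\subset\pi_1X$ be the preimage of a Lagrangian subspace. The form vanishes on $U=\Sigma N$ because it does so over $K$. The result of surgery on $U$ is $1$-truncated, and
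\[
\pi_1X_U=\ker\big(\pi_1X/N\to\Hom_R(N,R)\big).
\]
This kernel is zero, since $\pi_1X/N$ is torsion free and the map is an isomorphism over $K$.

Now suppose that $X$ is $0$-truncated. By (L4), the obstruction to lifting $q$ to $\Sigma^n\cQ^{gs}(X)$ lies in
\[
\pi_0\hom_R(X,\Sigma^n\Lambda')\cong\pi_0(\Sigma^nDX\otimes\Lambda')\cong\pi_0(X\otimes\Lambda').
\]
This group is zero by Lemma \ref{flat}, so $q$ lifts.

Next we apply Lemma \ref{below}, with $m=-1$ if $n=0$ and with $m=0$ otherwise. The subcomplex $U$ consists of free modules in degrees at most $m\leq0$, so $\cQ^{gs}(U)$ is $(-m)$-connective by (L4). Hence $\pi_0\Sigma^n\cQ^{gs}(U)=0$, and $q|_U$ is null. For $n=0$ the result of surgery is a free module in degree zero, so $W(R)\to L^s_0(R)$ is onto. For $n=1$ it is zero, so $L^s_{-1}(R)=0$. For $n=2$ it is a free module in degree one with a non-degenerate skew-symmetric form. This form is alternating since $2$ is a non-zero-divisor. It therefore has a symplectic basis, and $L^s_{-2}(R)=0$.

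It remains to prove injectivity. Let $P$ be a free module with a non-degenerate symmetric form which has a Lagrangian $L\to P$ for $\cQ^s$. By Lemma \ref{above} we may assume that $L$ is $0$-truncated, so that $DL\simeq P/L$ is $1$-truncated. The obstruction to lifting the null-homotopy of the form from $\cQ^s(L)$ to $\cQ^{gs}(L)$ lies in
\[
\pi_1\hom_R(L,\Lambda')\cong\pi_1(DL\otimes\Lambda'),
\]
which is zero by Lemma \ref{flat}. The two structures have the same duality, so $L$ is a Lagrangian for $\cQ^{gs}$. By (L5) the class of $P$ in $W(R)$ is zero.
\end{proof}

\subsection{The coniveau spectral sequence}\label{secss}

We follow the construction of \cite{BW}, keeping the terms that vanish when $2$ is a unit. Let $\cD^p\subset\cD(R)$ be the subcategory of complexes supported in codimension at least $p$. For a prime $\p$, let $\cD_\p\subset\cD(R_\p)$ be the subcategory of complexes with homology of finite length. All these categories carry the structure $\cQ^s$.

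\begin{lemma}\label{localization}
There are long exact sequences
\[
\dots\to L^s_n(\cD^{p+1})\to L^s_n(\cD^p)\to\bigoplus_{\hgt\p=p}L^s_n(\cD_\p)\to L^s_{n-1}(\cD^{p+1})\to\cdots .
\]
\end{lemma}

\begin{proof}
Localization identifies $\cD^p/\cD^{p+1}$ with $\bigoplus_\p\cD_\p$, compatibly with the dualities (see \cite[\S7]{BW}; this statement does not involve $2$). By (L3) we only need to identify the linear part of the induced Poincar\'e structure. On $\cD^p$ the linear part of $\cQ^s$ is represented by the ind-object $\Gamma^p\Lambda_R$, the local cohomology with supports in codimension at least $p$. On the quotient it is therefore represented by the localizations
\[
(\Gamma^p\Lambda_R)_\p\simeq\Gamma_\p(\Lambda_R\otimes R_\p)\simeq\Gamma_\p\Lambda_{R_\p}.
\]
These represent the linear parts of $\cQ^s$ on the categories $\cD_\p$.
\end{proof}

The next lemma is a case of the d\'evissage theorem of \cite{CHN}. We include the argument, since we need the explicit form of the isomorphism.

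\begin{lemma}\label{devissage}
Let $\p$ have height $p$. Then
\[
L^s_{q-p}(\cD_\p)\cong
\begin{cases}
W(\kappa(\p))&\text{if }q\equiv0\bmod4,\\
W(\kappa(\p))&\text{if }q\equiv2\bmod4\text{ and }2\in\p,\\
0&\text{otherwise.}
\end{cases}
\]
A form on a shift of a module $N$ corresponds to a class whose rank is $\ell(N)$ modulo $2$.
\end{lemma}

\begin{proof}
Write $q=2j$ or $q=2j-1$, and use the $t$-structure whose heart consists of the objects $\Sigma^{-j}N$ with $N$ of finite length. The relevant duality $D'=\Sigma^{p-q}D$ sends $\Sigma^{-j}N$ to $\Sigma^{j-q}\Ext^p(N,R_\p)$, so Lemma \ref{above} applies. If $q$ is odd, a $0$-truncated Poincar\'e object is also $1$-connective, hence zero.

If $q$ is even, a $0$-truncated Poincar\'e object lies in the heart. It is thus a module $N$ with a non-degenerate $(-1)^j$-symmetric form with values in $H^p_\p(R_\p)$. A Lagrangian submodule is a Lagrangian. Conversely, a Lagrangian $L$ gives an exact sequence $\pi_0L\to N\to D'\pi_0L$ in the heart, so the image of $\pi_0L$ is a Lagrangian submodule. The $L$-group is therefore the Witt group of such forms.

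By sublagrangian reduction \cite[\S6]{QSS}, which preserves the parity of the length, this is the Witt group of $(-1)^j$-symmetric forms over $\kappa(\p)$ with values in the one-dimensional socle of $H^p_\p(R_\p)$. Skew-symmetric forms are metabolic in characteristic different from $2$, and they are the same as symmetric forms in characteristic $2$.
\end{proof}

The isomorphisms depend on a generator of the socle, which we suppress. The two lemmas give a convergent spectral sequence
\begin{equation}\label{ss}
E_1^{p,q}=\bigoplus_{\hgt\p=p}L^s_{q-p}(\cD_\p)\ \Longrightarrow\ L^s_{q-p}(R),\qquad d_r\colon E_r^{p,q}\to E_r^{p+r,q+r-1}.
\end{equation}
It is concentrated in the columns $0\leq p\leq d$ and is four-periodic in $q$. Its odd rows are zero, so $d_r=0$ for even $r$.

\begin{defn}
The Gersten complex $C^\bullet(R)$ is the row $q=0$ of the $E_1$-page, and the dyadic complex $C^\bullet_\dy(R)$ is the row $q=2$. We write $H^p(R)$ and $H^p_\dy(R)$ for their cohomology groups. The complex \eqref{gersten} is $C^\bullet(R)$ augmented by $W(R)$.
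\end{defn}

By (L3) the differentials are the usual ones: a form on a lattice $N$ is sent to the linking form on the quotient of the dual lattice by $N$. Theorem \ref{comparison} and Lemma \ref{localization} for the discrete valuation rings $R_\p$ show that $H^0(R)=W_\nr(R)$.

A unit $u\in R$ acts on $\cQ^s$ by scaling forms. It therefore acts on the spectral sequence, and on each $W(\kappa(\p))$ this action is multiplication by $\la u\ra$.

\section{Calculations}

Until \S\ref{secquad}, $R$ is a regular local ring of mixed characteristic $(0,2)$ and dimension $d$.

\subsection{The top cohomology groups}\label{sectop}

\begin{prop}\label{top}
\begin{enumerate}
\item The group $H^d(R)$ is zero.
\item If $R/2$ does not have even index, then $H^d_\dy(R)=0$. More precisely, every element of $C^d_\dy(R)=W(k)$ is the boundary of a class of even rank in a single summand of $C^{d-1}_\dy(R)$.
\item If $R$ is excellent and $R/2$ has even index, the rank defines a surjection $H^d_\dy(R)\to\Z/2$.
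\end{enumerate}
\end{prop}

We begin by computing the last differential on forms of rank one. These generate the Witt group of any field, since a form is either diagonalizable or alternating. Let $\p$ be a prime of height $d-1$, let $A=R/\p$, and let $\omega=\Ext_R^{d-1}(A,R)$. As $A$ is Cohen--Macaulay we have $\Sigma^{d-1}DA\simeq\omega$, and $\omega$ is a canonical module for $A$.

\begin{lemma}\label{rank}
Let $j\in\{0,1\}$, and suppose that $2\in\p$ if $j=1$. A non-zero element $s\in\omega$ defines a form $\la s\ra$ of rank one in the summand $W(\kappa(\p))$ of $E_1^{d-1,2j}$, and $d_1\la s\ra$ has rank $\ell(\omega/As)$ modulo $2$.
\end{lemma}

\begin{proof}
The spectrum $\Sigma^{d-1}\hom_R(A\otimes A,R)\simeq\hom_R(A,\omega)$ is $0$-truncated. The multiplication $A\otimes A\to A$ identifies its $\pi_0$ with $\omega$, so the flip acts trivially on $\pi_0$. Shifting $A$ by $-j$ twists the action by $(-1)^j$, and hence
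\[
\pi_0\Sigma^{d-1-2j}\cQ^s(\Sigma^{-j}A)=\{s\in\omega\mid s=(-1)^js\}=\omega .
\]
The map from $\Sigma^{-j}A$ to its dual associated to $s$ is a shift of $s\colon A\to\omega$. Its cofiber is a shift of $\omega/As$, and we conclude by (L3) and Lemma \ref{devissage}.
\end{proof}

\begin{proof}[Proof of \ref{top}]
Since $k$ has characteristic $2$, the ring $W(k)$ satisfies $2=0$ and $\la u\ra^2=1$. Every class of odd rank thus has square one. It follows that a subgroup of $W(k)$ which is stable under scaling by units and contains a class of odd rank is all of $W(k)$.

For non-zero $g\in A$ and $s\in\omega$ we have
\begin{equation}\label{lengths}
\ell(\omega/Ags)=\ell(\omega/As)+\ell(A/gA).
\end{equation}
If $\ell(A/gA)$ is odd, the class $\la s\ra+\la gs\ra$ of even rank has a boundary of od rank, by Lemma \ref{rank}. The boundaries of the classes of even rank in $W(\kappa(\p))$ then exhaust $W(k)$. This proves ii). It also proves i), by taking for $A$ a regular quotient and for $g$ a uniformizer.

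For iii), let $A$ be a one-dimensional quotient domain of $R/2$. Its normalization $\tilde A$ is finite over $A$ and is a principal ideal domain. The submodule $\tilde\omega=\Hom_A(\tilde A,\omega)$ of $\omega$ is therefore of the form $\tilde As_0$. Duality gives $\ell(\omega/\tilde\omega)=\ell(\tilde A/A)$, so that
\[
\ell(\omega/As_0)=2\,\ell(\tilde A/A).
\]
Every form of rank one over $\kappa(\p)$ is isometric to $\la gs_0\ra$ for some non-zero $g\in A$. By \eqref{lengths} and the hypothesis its boundary has even rank. Hence the rank vanishes on the image of $d_1$.
\end{proof}

\subsection{Rings of dimension at most four}\label{seclow}

\begin{theorem}\label{low}
If $d\leq4$, there is an exact sequence
\[
0\longrightarrow H^2_\dy(R)\longrightarrow W(R)\longrightarrow W_\nr(R)\stackrel{d_3}{\longrightarrow}H^3_\dy(R)\longrightarrow0 .
\]
Moreover $d_3\colon H^1(R)\to H^4_\dy(R)$ is an isomorphism, and $H^2(R)=0$.
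\end{theorem}

\begin{proof}
We have $H^4(R)=0$ by Proposition \ref{top}. The only possible differentials of \eqref{ss} after $d_1$ are thus
\[
d_3\colon H^0(R)\to H^3_\dy(R)\qquad\text{and}\qquad d_3\colon H^1(R)\to H^4_\dy(R).
\]
We read off the claims from the abutment, which is given by Theorem \ref{comparison}. In total degree $0$ the $E_\infty$-page consists of $H^2_\dy(R)$ and the kernel of the first map, and the abutment is $W(R)$. In total degree $-1$ it consists of the cokernel of the first map and the kernel of the second. In total degree $-2$ it consists of $H^2(R)$ and the cokernel of the second map. In these last two degrees the abutment is zero.
\end{proof}

\begin{cor}\label{criterion}
Let $R$ be excellent. If $d=2$, the complex \eqref{gersten} is exact if and only if $R/2$ does not have even index. If $d=3$, it is exact in all degrees $p\geq0$ if and only if $R/2$ does not have even index.
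\end{cor}

\begin{proof}
Combine Theorem \ref{low} with Proposition \ref{top}.
\end{proof}

In dimension three there is a further obstruction in degree $-1$, coming from divisor classes. For $d=3$, the criterion stated in the introduction is therefore to be read as a statement about the degrees $p\geq0$ only.

\begin{cor}\label{classgroup}
Suppose that $d=3$, and that $R/2$ is normal and does not have even index. Then the kernel of $W(R)\to W(K)$ surjects onto $\Cl(R/2)/2$.
\end{cor}

\begin{proof}
The ranks define a surjection from $C^2_\dy(R)$ to the group of Weil divisors of $R/2$ modulo $2$. The module $\Ext^1_R(R/2,R)$ is free of rank one over $R/2$, say on $s$. By Lemma \ref{rank} for the localizations of $R$ at primes of height two, the boundary of $\la gs\ra\in C^1_\dy(R)$ maps to the divisor of $g$. We obtain a homomorphism $H^2_\dy(R)\to\Cl(R/2)/2$. By Proposition \ref{top} ii), any element of $C^2_\dy(R)$ can be made into a cocycle without changing its ranks. The homomorphism is therefore onto, and its source is the kernel in question by Theorem \ref{low}.
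\end{proof}

\subsection{Non-exactness in every degree}\label{secall}

\begin{theorem}\label{main}
Let $R$ be excellent of dimension $d\geq2$, and suppose that $R/2$ has even index. Then the complex \eqref{gersten} is not exact in degree $d-3$.
\end{theorem}

Before proving this we produce rings which satisfy the hypothesis.

\begin{cor}\label{rings}
For every $p\geq-1$ there is a regular local ring of dimension $p+3$ for which \eqref{gersten} is not exact in degree $p$. It can be chosen to be essentially of finite type over $\Z$, or to be complete with separably closed residue field.
\end{cor}

\begin{proof}
Put $d=p+3$, and let $V$ be a discrete valuation ring with uniformizer $2$ and residue field $k$. Let $f\in V[x_1,\dots,x_d]$ be homogeneous of degree at least two, and suppose that its reduction $\bar f$ has no non-trivial zero in any extension of $k$ of odd degree. Let $R$ be the localization or the completion of
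\[
V[x_1,\dots,x_d]/(f-2)
\]
at $(x_1,\dots,x_d)$. This is an excellent regular local ring of dimension $d$, in which $2=f$ is not zero.

Let $A$ be a one-dimensional quotient domain of $R/2$, and let $\mathfrak n$ be a maximal ideal of its normalization $\tilde A$, with valuation $v_{\mathfrak n}$. Choose $i$ such that $v_{\mathfrak n}(x_i)$ is minimal. The residues of the $x_j/x_i$ form a non-trivial zero of $\bar f$ in $\tilde A/\mathfrak n$, so this field has even degree over $k$. Therefore
\[
\ell(A/gA)=\sum_{\mathfrak n}[\tilde A/\mathfrak n:k]\,v_{\mathfrak n}(g)
\]
is even for every $g\neq0$, and Theorem \ref{main} applies to $R$.

It remains to choose $\bar f$. For $V=\Z_{(2)}$, let $e\geq d$ be a power of $2$, and restrict the norm form of $\F_{2^e}/\F_2$ to a subspace of dimension $d$. It has no non-trivial zero over an extension $k'$ of odd degree, since $\F_{2^e}\otimes k'$ is a field. For the second claim, take $k$ separably closed with elements $t_1,\dots,t_d$ which are linearly independent over $k^2$, and let $\bar f=\sum t_ix_i^2$. This form has no non-trivial zero in $k$, and $k$ has no proper extension of odd degree.
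\end{proof}

\begin{proof}[Proof of \ref{main}]
By Proposition \ref{top}, a form of rank one in $C^d_\dy(R)=W(k)$ is non-zero in $H^d_\dy(R)$. For $d=2$ we conclude by Theorem \ref{low}.

Suppose that $d\geq3$, and put $c=d-3$. Let $S$ be the quotient of $R$ by $c$ elements of a regular system of parameters. It is a regular local ring of dimension three. Moreover $2\neq0$ in $S$, since otherwise $R/2$ would have a discrete valuation ring as a quotient, and its index would not be even.

The Koszul resolution gives an equivalence of $S$-modules $\hom_R(S,R)\simeq\Sigma^{-c}S$. For $X\in\cD(S)$ it induces a natural $\Z/2$-equivariant map
\[
\Sigma^{-c}\hom_S(X\otimes_SX,S)\longrightarrow\hom_R(X\otimes_RX,R).
\]
The associated map $\Sigma^{-c}\hom_S(X,S)\to\hom_R(X,R)$ is an equivalence by adjunction. Restriction of scalars is thus a Poincar\'e functor $(\cD(S),\Sigma^{-c}\cQ^s)\to(\cD^c,\cQ^s)$. It preserves complexes with homology of finite length, so we obtain a commutative square
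\[
\begin{array}{ccc}
C^3_\dy(S)&\longrightarrow&L^s_{-1}(S)\\[2pt]
\big\downarrow&&\big\downarrow\\[2pt]
C^d_\dy(R)=L^s_{2-d}(\cD^d)&\longrightarrow&L^s_{2-d}(\cD^{d-3}).
\end{array}
\]
The left vertical map sends a form of rank one to a form $\nu$ of rank one, and $L^s_{-1}(S)=0$ by Theorem \ref{comparison}. Hence $\nu$ maps to zero in $L^s_{2-d}(\cD^{d-3})$. By the construction of \eqref{ss} this means that $\nu$ is zero in $E_4^{d,2}$.

On the other hand, $\nu$ is not zero in $E_3^{d,2}=H^d_\dy(R)$. The differential
\[
d_3\colon H^{d-3}(R)\longrightarrow H^d_\dy(R)
\]
is therefore non-zero, which proves the theorem for $d\geq4$. It also proves it for $d=3$, since $d_3$ vanishes on the image of $W(R)$ in $H^0(R)$.
\end{proof}

\begin{example}
When $d=3$ one can write down a binary form which violates purity. Let $a=(a_1,a_2,a_3)$ be a regular system of parameters, and write $2=a\cdot b$ with $b\in R^3$. Let $E_a$ and $E_b$ be the skew-symmetric matrices of the cross products with $a$ and $b$, and choose a matrix $C$ with $C-C^t=E_b$. Since $E_aE_bE_a=-(a\cdot b)E_a=-2E_a$, the matrix
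\[
G=E_a+E_aCE_a
\]
is symmetric. As $Ga=0$, it defines a symmetric form on $N=R^3/Ra$.

By the exactness of the Koszul complex, $E_a$ maps $N$ isomorphically onto $\Hom_R(N,R)=\ker(a^t)$. The matrix $1+E_aC$ is invertible and satisfies $a^t(1+E_aC)=a^t$, so $G=(1+E_aC)E_a$ is also an isomorphism onto $\ker(a^t)$. The cofiber of $N\to DN$ is thus a shift of $\Ext^1_R(N,R)=k$. By (L3), the class of $N\otimes K$ is unramified, and its image under $d_3$ is a form of rank one. If $R$ is excellent and $R/2$ has even index, this class does not come from $W(R)$.
\end{example}

\subsection{Quadratic forms}\label{secquad}

\begin{theorem}\label{quadratic}
Let $R$ be a regular domain of dimension at most $3$ in which $2\neq0$. Then $W^q(R)\to W^q(K)$ is injective. If $R$ is local, two non-singular quadratic forms over $R$ which are isometric over $K$ are isometric over $R$.
\end{theorem}

As for bilinear forms, the possible kernel is a second cohomology group with coefficients in skew forms along $2=0$. This time the coefficients are a quotient of $\pi_0\Phi^{\Z/2}\THR$, which is quasi-coherent.

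\begin{lemma}\label{arf}
For every ring $A$ there is a natural homomorphism $T(A)\to L^q_2(A)$. If $A$ is local this map is surjective, and $L^q_n(A)=0$ for odd $n$.
\end{lemma}

\begin{proof}
A skew-quadratic form is an alternating form $\lambda$ on a projective module $P$, together with a function $\mu\colon P\to A/2$ such that $\mu(re)=r^2\mu(e)$ and $\mu(e+f)=\mu(e)+\mu(f)+\lambda(e,f)$. For $a,b\in A/2$ let $\theta(a,b)$ be the form with symplectic basis $e,f$ and with $\mu(e)=a$, $\mu(f)=b$. It is metabolic if $a$ or $b$ is zero.

In $\theta(a,b)\perp\theta(a',b')$, the symplectic pairs $(e+e',f)$ and $(e',f'-f)$ exhibit an isometry with $\theta(a+a',b)\perp\theta(a',b+b')$. Taking $a=a'$ or $b=b'$ shows that the class of $\theta(a,b)$ is biadditive. In $\theta(r^2a,b)\perp\theta(a,r^2b)$, the vectors $e+re'$ and $rf-f'$ span a Lagrangian. So $\theta$ factors through $T(A)$. Over a local ring every non-degenerate alternating form has a symplectic basis, which proves surjectivity.

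For the last claim we apply Lemma \ref{below} to $\Sigma^n\cQ^q$ with $n=2m+1$. The spectrum $\Sigma^n\cQ^q(U)$ is $1$-connective, so $q|_U$ is null, and the result of surgery is zero.
\end{proof}

\begin{proof}[Proof of \ref{quadratic}]
Let $X=\Spec R$. The Karoubi-invariant version of quadratic $L$-theory satisfies Nisnevich descent \cite{CHN}, \cite{HL}. On regular schemes it agrees with $L^q$, since their negative $K$-groups vanish \cite{IV}. Let $\mathcal L_j$ be the Nisnevich sheaf on $X$ associated to $L^q_j$. Since the Nisnevich cohomological dimension is bounded by the Krull dimension, there is a convergent spectral sequence
\[
H^i_{\mathrm{Nis}}(X,\mathcal L_j)\Longrightarrow L^q_{j-i}(R),\qquad 0\leq i\leq3 .
\]
By Lemma \ref{arf} the sheaves $\mathcal L_1$ and $\mathcal L_3$ are zero.

For an \'etale $R$-algebra $R'$ the relative Frobenius is an isomorphism $M_R\otimes_RR'\cong M_{R'}$. Hence $T(R')\cong T(R)\otimes_RR'$, and $T$ is a quasi-coherent sheaf. By Lemma \ref{arf} there is an exact sequence of sheaves
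\[
0\longrightarrow\mathcal N\longrightarrow T\longrightarrow\mathcal L_2\longrightarrow0 .
\]
These sheaves are supported on $\Spec R/2$, which has dimension at most two, so $H^3_{\mathrm{Nis}}(X,\mathcal N)=0$. As $X$ is affine we also have $H^2_{\mathrm{Nis}}(X,T)=0$. Therefore $H^2_{\mathrm{Nis}}(X,\mathcal L_2)=0$. It follows that a class in $W^q(R)=L^q_0(R)$ is zero if it vanishes over each henselization $R_\p^h$.

Now let $q$ be a non-singular quadratic form over $R$ which is hyperbolic over $K$. Its scheme of Lagrangians is smooth and projective over $R$, and has a $K$-point. By the valuative criterion, applied successively along a regular system of parameters of $R_\p$, it has a $\kappa(\p)$-point. By smoothness this point lifts to $R_\p^h$. Hence the class of $q$ in $W^q(R)$ is zero. The last assertion follows from Witt cancellation for non-singular quadratic forms over local rings \cite[Chapter III]{Baeza}.
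\end{proof}

\phantomsection\addcontentsline{toc}{section}{References}
\begin{thebibliography}{BGPW02}

\bibitem[AF91]{AF}
L.~L. Avramov and H.-B. Foxby, \emph{Homological dimensions of unbounded complexes}, J. Pure Appl. Algebra \textbf{71} (1991), 129--155.

\bibitem[Bae78]{Baeza}
R.~Baeza, \emph{Quadratic forms over semilocal rings}, Lecture Notes in Math., vol. 655, Springer, 1978.

\bibitem[BGPW02]{BGPW}
P.~Balmer, S.~Gille, I.~Panin, and C.~Walter, \emph{The Gersten conjecture for Witt groups in the equicharacteristic case}, Doc. Math. \textbf{7} (2002), 203--217.

\bibitem[BW02]{BW}
P.~Balmer and C.~Walter, \emph{A Gersten--Witt spectral sequence for regular schemes}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 127--152.

\bibitem[CDH$^+$I]{I}
B.~Calm\`es, E.~Dotto, Y.~Harpaz, F.~Hebestreit, M.~Land, K.~Moi, D.~Nardin, T.~Nikolaus, and W.~Steimle, \emph{Hermitian K-theory for stable $\infty$-categories I: Foundations}, Selecta Math. (N.S.) \textbf{29} (2023).

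\bibitem[CDH$^+$II]{II}
The same authors, \emph{Hermitian K-theory for stable $\infty$-categories II: Cobordism categories and additivity}, arXiv:2009.07224.

\bibitem[CDH$^+$III]{III}
The same authors, \emph{Hermitian K-theory for stable $\infty$-categories III: Grothendieck-Witt groups of rings}, arXiv:2009.07225.

\bibitem[CDH$^+$IV]{IV}
The same authors, \emph{Hermitian K-theory for stable $\infty$-categories IV: Karoubi-Grothendieck-Witt theory}, arXiv:2611.13248.

\bibitem[\v{C}es22]{Ces}
K.~\v{C}esnavi\v{c}ius, \emph{Problems about torsors over regular rings}, Acta Math. Vietnam. \textbf{47} (2022), 39--107.

\bibitem[CHN24]{CHN}
B.~Calm\`es, Y.~Harpaz, and D.~Nardin, \emph{A motivic spectrum representing hermitian K-theory}, arXiv:2402.15136.

\bibitem[DMP24]{DMP}
E.~Dotto, K.~Moi, and I.~Patchkoria, \emph{On the geometric fixed points of real topological cyclic homology}, J. Lond. Math. Soc. (2) \textbf{109} (2024).

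\bibitem[DMPR17]{DMPR}
E.~Dotto, K.~Moi, I.~Patchkoria, and S.~P. Reeh, \emph{Real topological Hochschild homology}, arXiv:1711.10226; J. Eur. Math. Soc. \textbf{23} (2021), 63--152.

\bibitem[Dot24]{Dotto}
E.~Dotto, \emph{An analogue of the Milnor conjecture for the de Rham-Witt complex in characteristic 2}, preprint, 2024.

\bibitem[HL25]{HL}
M.~Hoyois and M.~Land, \emph{Grothendieck-Witt theory of derived schemes}, arXiv:2508.08905.

\bibitem[H{\o}g17]{Hog}
A.~H{\o}genhaven, \emph{On the geometric fixed points of real topological Hochschild homology}, arXiv:1710.01817.

\bibitem[Jac18]{Jac}
J.~A. Jacobson, \emph{Cohomological invariants for quadratic forms over local rings}, Math. Ann. \textbf{370} (2018), 309--329.

\bibitem[Kat82]{Kato}
K.~Kato, \emph{Symmetric bilinear forms, quadratic forms and Milnor $K$-theory in characteristic two}, Invent. Math. \textbf{66} (1982), 493--510.

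\bibitem[Ker09]{Kerz}
M.~Kerz, \emph{The Gersten conjecture for Milnor $K$-theory}, Invent. Math. \textbf{175} (2009), 1--33.

\bibitem[Kne77]{Kne}
M.~Knebusch, \emph{Symmetric bilinear forms over algebraic varieties}, Conference on Quadratic Forms 1976, Queen's Papers in Pure and Appl. Math., vol.~46, 1977, pp.~103--283.

\bibitem[Oja82]{Oja}
M.~Ojanguren, \emph{A splitting theorem for quadratic forms}, Comment. Math. Helv. \textbf{57} (1982), 145--157.

\bibitem[OP99]{OP}
M.~Ojanguren and I.~Panin, \emph{A purity theorem for the Witt group}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{32} (1999), 71--86.

\bibitem[OVV07]{OVV}
D.~Orlov, A.~Vishik, and V.~Voevodsky, \emph{An exact sequence for $K^M_*/2$ with applications to quadratic forms}, Ann. of Math. (2) \textbf{165} (2007), 1--13.

\bibitem[Par82]{Par82}
W.~Pardon, \emph{A ``Gersten conjecture'' for Witt groups}, Algebraic $K$-theory, Part II (Oberwolfach, 1980), Lecture Notes in Math., vol. 967, Springer, 1982, pp.~300--315.

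\bibitem[Par84]{Par84}
W.~Pardon, \emph{A relation between Witt groups and zero-cycles in a regular ring}, Algebraic $K$-theory, number theory, geometry and analysis (Bielefeld, 1982), Lecture Notes in Math., vol. 1046, Springer, 1984, pp.~261--328.

\bibitem[QSS79]{QSS}
H.-G. Quebbemann, W.~Scharlau, and M.~Schulte, \emph{Quadratic and Hermitian forms in additive and abelian categories}, J. Algebra \textbf{59} (1979), 264--289.

\bibitem[Ran80]{Ran}
A.~Ranicki, \emph{The algebraic theory of surgery I. Foundations}, Proc. London Math. Soc. (3) \textbf{40} (1980), 87--192.

\bibitem[Sch25]{Sch}
M.~Schlichting, \emph{Symmetric versus genuine symmetric forms in Hermitian K-theory}, preprint, 2025.

\bibitem[vdK77]{vdK}
W.~van~der Kallen, \emph{The $K_2$ of rings with many units}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{10} (1977), 473--515.

\bibitem[Wei85]{Weiss}
M.~Weiss, \emph{Surgery and the generalized Kervaire invariant I}, Proc. London Math. Soc. (3) \textbf{51} (1985), 146--192.

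\bibitem[Wei13]{Weibel}
C.~A. Weibel, \emph{The $K$-book}, Graduate Studies in Mathematics, vol. 145, Amer. Math. Soc., 2013.

\end{thebibliography}

\end{document}
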